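\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{problem}{Problem}

\begin{document}
\title{Predicting truncated congruential generators with secret parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm that predicts a linear congruential generator from the leading $O(\sqrt{\log m})$ bits of its terms. The modulus $m$, the multiplier, the increment and the seed are all unknown to the algorithm. For every choice of these parameters it makes at most $(\log m)^{O(1)}$ mistakes in total. To our knowledge, such a guarantee was previously available only when all but $O(\log\log m)$ bits are revealed, and the analysis of Stern's attack for a secret modulus was heuristic. The result extends to linear recurrences of higher order.
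\end{abstract}

{\footnotesize{\em Keywords}: truncated linear congruential generator, multiple recursive generator, lattice reduction, linear recurrence sequences, mistake bound

Math Subject Classification 2020: 11K45, 11Y16, 11B37, 94A60}

\section{Introduction}

Given integers $m\ge2$, $a$, $b$ and $0\le x_0<m$, the linear congruential generator is the sequence
\begin{equation}\label{lcg}
x_{i+1}\equiv ax_i+b \pmod m,\qquad 0\le x_i<m.
\end{equation}
Define $n$ by $2^{n-1}<m\le 2^n$. The truncated generator reveals only the leading $s$ bits of each term:
\begin{equation}\label{trunc}
y_i:=\lfloor x_i/2^{n-s}\rfloor .
\end{equation}
The basic question about it, which goes back to Knuth~\cite{knuth}, is whether an observer who does not know $m,a,b,x_0$ can continue the sequence $(y_i)$.

A \emph{predictor} is a deterministic algorithm that is given $n$ and $s$ and, for $i=0,1,2,\ldots$, first announces a guess for $y_i$ and then receives its true value. We call it \emph{efficient} if the $i$-th round takes time polynomial in $n$ and $\log(i+2)$. Its quality is measured by the total number of wrong guesses. One cannot ask for all mistakes to occur early. For example, if $a=b=1$ then the output may stay constant for almost $2^{n-s}$ rounds, and nothing indicates when it will change.

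Boyar~\cite{boyar1} constructed a predictor for $s=n$, and Krawczyk~\cite{krawczyk} extended her result to a wide class of untruncated recurrences. Boyar~\cite{boyar2} also allowed a few bits to be hidden.

\begin{theoremb}
If $n-s=O(\log n)$ then every sequence~\eqref{lcg},~\eqref{trunc} can be predicted in polynomial time with $n^{O(1)}$ mistakes.
\end{theoremb}

The attacks that hide more bits are based on lattice reduction. Frieze, H\aa stad, Kannan, Lagarias and Shamir~\cite{fhkls} assume that $m$ and $a$ are known and that $a$ avoids an exceptional set. Stern~\cite{stern} considered a secret multiplier with $s$ proportional to $n$. For known $m$ he showed that a positive proportion of the bits can almost always be predicted. For secret $m$ his method depends on an unproved randomness assumption. It was developed further by Joux and Stern~\cite{js} and by Contini and Shparlinski~\cite{cs}, and adapted to recurrences of higher order by Sun, Zhu and Zheng~\cite{szz}. These algorithms perform well in experiments, but their analysis is heuristic. As far as we know, the following problem has remained open.

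\begin{problem}
Is there a provably efficient predictor with $n^{O(1)}$ mistakes if all parameters of~\eqref{lcg} are secret and a fixed positive proportion of the bits is hidden?
\end{problem}

We give a positive answer for all values of the parameters, and we need only $O(\sqrt n)$ bits of each term. The proof applies to every sequence that satisfies
\begin{equation}\label{mrg}
x_{i+k}\equiv a_{k-1}x_{i+k-1}+\cdots+a_0x_i\pmod m,\qquad 0\le x_i<m,
\end{equation}
where the predictor is given $k$ but not the integers $a_0,\ldots,a_{k-1}$. The sequence~\eqref{lcg} is of this form with $k=2$ and characteristic polynomial $(X-1)(X-a)$.

\begin{theorem}\label{th1}
There exist an absolute constant $C$ and an efficient predictor with the following property. Let $C\sqrt{kn}\le s\le n$. Then for every modulus $2^{n-1}<m\le2^n$ and every sequence~\eqref{mrg}, the predictor makes at most $n^C$ mistakes on the infinite sequence~\eqref{trunc}.
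\end{theorem}

In particular, no distribution of the parameters makes such a generator cryptographically secure. At least one of the first $\lfloor n^C\rfloor+1$ guesses is correct, while for independent uniform $s$-bit blocks this happens with probability at most $(n^C+1)2^{-s}$.

For a prime modulus we also recover $m$ and $a$, which is the goal of Stern's attack.

\begin{theorem}\label{th2}
There exist an absolute constant $C$ and a deterministic polynomial time algorithm with the following property. Suppose that in~\eqref{lcg} the modulus $m$ is prime, $x_1\ne x_0$, and $a$ is a unit of multiplicative order greater than $n^C$ modulo $m$. If $C\sqrt{2n}\le s\le n$ then the algorithm computes $m$ and $a\bmod m$ from the outputs $y_i$ with $i\le n^C$.
\end{theorem}

The condition on $a$ excludes only $n^{O(1)}$ residues. We do not optimise $C$, and we make no claim for $s=o(\sqrt{kn})$.

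All constants implied by the symbols $O$ and $\ll$ are absolute and do not depend on $C$. We write $|Q|$ for the sum of the absolute values of the coefficients of a polynomial $Q$, and $\|\cdot\|$ for the Euclidean norm. A polynomial is often identified with its vector of coefficients.

\section{General setup}

This section collects three tools. They are standard or follow quickly from standard results, and we state them in the form in which they are used. We also use freely that integer kernels and Hermite normal forms can be computed in polynomial time~\cite{kb}.

For a polynomial $Q=\sum_tQ_tX^t$ and a sequence $e=(e_j)$ put
$$
(Q*e)_j:=\sum_tQ_te_{j+t}.
$$
Then $Q*(R*e)=(QR)*e$. We say that $Q$ \emph{kills} a finite sequence $e_0,\ldots,e_T$ if $(Q*e)_j=0$ for all $0\le j\le T-\deg Q$.

\medskip
{\bf Short vectors.} Lattice reduction finds a sublattice that contains all the short vectors.

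\begin{lemma}\label{lem1}
Given a basis of a lattice $L\subset\ZZ^M$ of rank $K$ and an integer $B\ge1$, one can compute in polynomial time linearly independent $\vb_1,\ldots,\vb_{K'}\in L$ such that $\|\vb_i\|\le2^{K/2}B$ and every $\vv\in L$ with $\|\vv\|\le B$ has the form
$$
\vv=\sum_{i\le K'}t_i\vb_i,\qquad t_i\in\ZZ,\qquad \sum_i|t_i|\le4^KB.
$$
\end{lemma}

\begin{proof}
Compute an LLL-reduced basis $\vb_1,\ldots,\vb_K$ with Gram--Schmidt vectors $\vb_i^*$. By~\cite{lll}, $\|\vb_i\|\le2^{(j-1)/2}\|\vb_j^*\|$ for $i\le j$. Let $K'$ be the largest index with $\|\vb^*_{K'}\|\le B$, or $0$ if there is none. The bound for $\|\vb_i\|$ follows. If the last non-zero coordinate of $\vv$ is $t_j$ then $\|\vv\|\ge\|\vb_j^*\|$, and so $j\le K'$.

Since $\|\vb_1\|\ge1$, all $\|\vb_j^*\|$ are at least $2^{-(K-1)/2}$. The coordinates of $\vv$ with respect to the vectors $\vb_j^*$ are therefore at most $2^{(K-1)/2}B$ in absolute value. The Gram--Schmidt coefficients lie in $[-1/2,1/2]$, so back substitution gives $|t_i|\le(3/2)^{K-i}2^{(K-1)/2}B$. The sum of these bounds is at most $4^KB$.
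\end{proof}

{\bf Bounded recurrence sequences.} For $d\ge2$ define the monic polynomial
$$
\Phi_d:=X^d\prod_{t=1}^{2d^2}(X^t-1)^d.
$$
It satisfies $\deg\Phi_d\ll d^5$ and $|\Phi_d|\le2^{2d^3}$. The next lemma replaces an unknown recurrence by this known one. It is a quantitative form of Kronecker's theorem.

\begin{lemma}\label{lem2}
There is an absolute constant $c_0$ with the following property. Let $A\ge2$ and $T\ge c_0d^3\log A$. Let $e_0,\ldots,e_T$ be integers with $|e_j|\le A$. If this sequence is killed by a non-zero $R\in\ZZ[X]$ with $\deg R\le d$ and $|R|\le A$, then it is killed by $\Phi_d$.
\end{lemma}

\begin{proof}
Write $R=X^\nu R_0$ with $R_0(0)\neq0$. The sequence $e_\nu,\ldots,e_T$ extends uniquely to a two-sided rational sequence $\tilde e$ with $R_0*\tilde e=0$. Let $G\in\ZZ[X]$ be a primitive generator of the annihilator of $\tilde e$ in $\QQ[X]$. It also generates the annihilator in $\CC[X]$. Since $G$ divides $R$, comparison of Mahler measures gives $|G|\le2^dA$.

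Let $\alpha$ be a root of $G$, so that $\alpha\ne0$. The sequence $\xi:=\frac{G}{X-\alpha}*\tilde e$ is non-zero and satisfies $\xi_{j+1}=\alpha\xi_j$. Hence none of its terms vanishes. For $d\le j\le T-d$ one has
$$
\xi_j=\sum_{i<\deg G}e_{j+i}\sum_{t>i}G_t\alpha^{t-i-1}.
$$
If $h$ denotes the absolute logarithmic Weil height, this gives $h(\xi_j)\le\log(d2^dA^2)+d\,h(\alpha)$. From $\alpha^{T-2d}=\xi_{T-d}/\xi_d$ we get
$$
(T-4d)\,h(\alpha)\le2\log(d2^dA^2).
$$
Dobrowolski's theorem~\cite{dob} implies that a non-zero algebraic number of degree at most $d$ is either a root of unity or has height $\gg d^{-2}$. For large $c_0$ the second option is impossible.

Thus all roots of $G$ are roots of unity. Their orders $t$ satisfy $\sqrt{t/2}\le\varphi(t)\le d$, and their multiplicities are at most $d$. Therefore $X^\nu G$ divides $\Phi_d$ in $\QQ[X]$, and the lemma follows.
\end{proof}

{\bf Locating a point.} We need the ellipsoid method for a polyhedron that consists of one point.

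\begin{lemma}\label{lem3}
Let $\vu\in\QQ^d$ be an unknown point whose coordinates have numerators and denominators bounded by $2^L$. There is a deterministic algorithm which, given $d$ and $L$, proposes points $\vw\in\QQ^d$ one at a time and accepts as an answer to $\vw$ any $\vg\in\QQ^d$ with $\vg\cdot\vu<\vg\cdot\vw$. It proposes $\vu$ after a number of answers that is polynomial in $d$ and $L$. Each answer is processed in time polynomial in $d$, $L$ and the length of that answer.
\end{lemma}

\begin{proof}
Gr\"otschel, Lov\'asz and Schrijver~\cite[Chapter~6]{gls} proved that a point of a non-empty rational polyhedron, given by a bound on its encoding length and a strong separation oracle, can be found in oracle-polynomial time. We apply this to $\{\vu\}$.

Their theorem assumes that the answers are not too long. Given $\vg\in\QQ^d$ and an integer $Z$, the algorithm of Frank and Tardos~\cite{ft} computes in polynomial time a vector $\bar\vg\in\ZZ^d$ with entries bounded by $2^{4d^3}Z^{d(d+2)}$ such that $\vg\cdot\vv$ and $\bar\vg\cdot\vv$ have the same sign for all $\vv\in\ZZ^d$ of $\ell^1$-norm less than $Z$. A positive multiple of $\vu-\vw$ is such a vector $\vv$, with $\log Z$ polynomial in $d$, $L$ and the length of $\vw$. So we may replace every answer $\vg$ by $\bar\vg$.
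\end{proof}

\section{Outline of the method from~\cite{stern}}

We fix the notation for the rest of the paper:
$$
r:=\lceil\sqrt{kn}\rceil,\qquad H:=2^r,\qquad z_i:=\frac{x_i}{2^{n-s}},\qquad \mu:=\frac m{2^{n-s}}.
$$
Thus $0\le y_i\le z_i<\mu$ and $z_i-y_i<1$. The condition $C\sqrt{kn}\le s\le n$ gives $C\le r\le n$. We choose $C$ so large that
\begin{equation}\label{mu}
\mu\ge H^{100}
\end{equation}
and that each of the finitely many fixed polynomials in $r$ which occur below is smaller than $H$. Note also that $m^k\le2^{r^2}$.

Let $f$ be the characteristic polynomial of~\eqref{mrg}. The ring $\ZZ[X]/(m,f)$ has $m^k\le H^r$ elements. Hence two distinct polynomials of degree at most $r$ with coefficients in $\{0,\ldots,H\}$ have the same image in it. We multiply their difference by a power of $X$ and obtain a polynomial $P$ of degree exactly $r$, with coefficients bounded by $H$, such that
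\begin{equation}\label{P}
P*z=\mu\kappa,\qquad \kappa_j\in\ZZ,\qquad |\kappa_j|\le|P|\le H^2.
\end{equation}
The polynomial $P$ is used only in the analysis. The predictor does not know it.

Stern finds polynomials $Q$ with small coefficients for which $Q*y$ vanishes at several consecutive places. For a typical multiplier they annihilate the generator modulo $m$, and one expects to read off $m$ from their resultants or from the lattice that they generate. There are two obstacles to a proof. For special multipliers $Q$ need not annihilate the generator. Moreover, the polynomials that are found may be too dependent to determine $m$.

We keep a version of Stern's lattice, but extract from it only an approximation to some rational multiple of $\mu$. Call a positive integer $\sigma$ a \emph{scale} if there exist integers $p,q$ with
\begin{equation}\label{scale}
|q\sigma-p\mu|\le H^{12},\qquad 1\le p\le H^{11},\qquad 1\le q\le H.
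\end{equation}
Every scale satisfies $\sigma\ge\mu/H^2$. Once a scale is chosen, we fix one such pair $p,q$ and put
$$
m':=pm/q.
$$
The numbers $p$, $q$ and $m'$ remain unknown to the predictor.

\section{Sketch of the proof}

Put
$$
\Phi:=\Phi_{3r},\qquad \Psi:=\Phi^2,\qquad D:=\deg\Psi\ll r^5,\qquad N:=r^9.
$$
The main point is that the truncated outputs determine the sequence $\Psi*x$ \emph{exactly}, up to one unknown constant factor. The steps are as follows.

\begin{itemize}
\item[\bf 1] From $N+1$ consecutive outputs, either find a scale or conclude that $\Phi$ kills the corresponding terms of $x$.
\item[\bf 2.1] Given a scale $\sigma$, find one polynomial $Q$ such that $Q*y$ is close to a multiple of $\sigma$ along the whole block of $N+1$ outputs.
\item[\bf 2.2] Show that this approximate relation becomes exact after applying $\Phi$.
\item[\bf 2.3] Use the exact relation to compute $(\Psi*x)/m'$.
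\item[\bf 3.1] Write every $x_i$ as a known linear form in one unknown point $\vu\in\QQ^{D+1}$.
\item[\bf 3.2] Show that, outside few exceptional rounds, the next form is known in advance up to a reduction modulo a multiple of $m$.
\item[\bf 3.3] Turn every mistake in the remaining rounds into an answer for Lemma~\ref{lem3}.
\end{itemize}

Theorem~\ref{th2} is derived from steps 1 -- 2.3 in the last section. Every shift of $x$ satisfies~\eqref{mrg} and~\eqref{P}, so in those steps we index the block by $0,\ldots,N$.

\section{Finding a scale: the proof of step 1}

\begin{proposition}\label{prop1}
There is a polynomial time algorithm which, given $y_0,\ldots,y_N$, either outputs a scale or reports that it found none. In the second case $\Phi$ kills $x_0,\ldots,x_N$.
\end{proposition}

\begin{proof}
For $0\le j\le N-4r$ consider the lattice of rank $3r+1$
$$
L_j:=\big\{\big(Q,(Q*y)_j,\ldots,(Q*y)_{j+r-1}\big):\ Q\in\ZZ[X],\ \deg Q\le3r\big\}.
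$$
Apply Lemma~\ref{lem1} to each $L_j$ with $B=H^6$. The resulting vectors have norm at most $H^8$. If the polynomial $Q$ of one of them satisfies
\begin{equation}\label{test}
\sigma:=|(Q*y)_{j+r}|>H^{12},
\end{equation}
the algorithm outputs $\sigma$. Otherwise it reports that it found no scale.

Suppose that~\eqref{test} holds. We have $|Q|\le H^9$, and hence $|(Q*z)_{j+t}|\le H^8+H^9$ for $0\le t<r$. By~\eqref{P},
$$
\sum_{t=0}^rP_t\,(Q*z)_{j+t}=\mu p',\qquad p':=(Q*\kappa)_j\in\ZZ,\qquad |p'|\le H^{11}.
$$
Therefore
$$
|P_r\,(Q*y)_{j+r}-p'\mu|\le|P|(H^8+H^9)\le H^{12}.
$$
Together with~\eqref{test}, this shows that $p'\ne0$. So~\eqref{scale} holds with $q=|P_r|$ and $p=|p'|$.

Now suppose that~\eqref{test} never holds. Consider the $r$ linear equations $(S*\kappa)_j=0$, $0\le j<r$, in the $2r+1$ coefficients of a polynomial $S$ of degree at most $2r$. By Siegel's lemma they have a non-zero integer solution with coefficients bounded by $(2r+1)H^2$. Put $R:=PS$. Then $\deg R\le3r$ and $|R|\le H^5$. All terms of $R*z=\mu\,S*\kappa$ are multiples of $\mu$, and the first $r$ of them vanish.

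We claim that $R$ kills $z_0,\ldots,z_N$. If not, let $j^*$ be the least index with $(R*z)_{j^*}\ne0$, so that $r\le j^*\le N-\deg R$. Put
$$
t:=\max\{0,\,j^*+3r-N\},\qquad j:=j^*-t-r,\qquad R':=X^tR.
$$
Then $\deg R'\le3r$ and $0\le j\le N-4r$. The sequence $R'*z$ vanishes at the places $j,\ldots,j+r-1$. Hence the vector of $L_j$ that corresponds to $R'$ has norm at most $(r+1)H^5\le H^6$. By Lemma~\ref{lem1} it is an integer combination of the computed vectors, and the absolute values of the coefficients sum to at most $4^{3r+1}H^6\le H^{13}$. Since~\eqref{test} fails for all these vectors, $|(R'*y)_{j+r}|\le H^{25}$. On the other hand,
$$
|(R'*y)_{j+r}|\ge|(R*z)_{j^*}|-|R|\ge\mu-H^5.
$$
This contradicts~\eqref{mu} and proves the claim. It remains to apply Lemma~\ref{lem2} to $x_0,\ldots,x_N$ with $d=3r$ and $A=2^{r^2}$.
\end{proof}

\section{Exact values: the proof of steps 2.1 -- 2.3}

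\begin{proposition}\label{prop2}
Given a scale $\sigma$ and $y_0,\ldots,y_N$, one can compute the rational numbers $(\Psi*x)_j/m'$, $0\le j\le N-D$, in polynomial time.
\end{proposition}

The scale may have been obtained from a different block of outputs. The proof occupies the rest of this section.

\medskip
{\bf An approximate relation.} For $0\le J\le N-r+1$ define the lattice
$$
M_J:=\big\{(Q,e_0,\ldots,e_{J-1}):\ Q\in\ZZ[X],\ \deg Q\le r,\ e_j\in(Q*y)_j+\sigma\ZZ\big\}.
$$
It contains the vector $\vv_J$ given by $Q=pP$ and $e_j=p(P*y)_j-\sigma q\kappa_j$. By~\eqref{P} and~\eqref{scale},
$$
|e_j|\le p|P|+|p\mu-q\sigma|\,|\kappa_j|\le H^{13}+H^{14}.
$$
Thus $\|\vv_J\|\le H^{15}$.

The rank of $M_{N-r+1}$ is too large for Lemma~\ref{lem1} to be useful. We therefore add the coordinates one at a time, as in the gradual sub-lattice reduction of van Hoeij and Novocin~\cite{hn}. For each $J$ we construct at most $2r+2$ linearly independent vectors of $M_J$, of norm at most $H^{17}$, whose integer span contains $\vv_J$.

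For $J=0$ take the standard basis of $\ZZ^{r+1}$. To pass from $J$ to $J+1$, append the coordinate $(Q*y)_J$ to each of the current vectors and adjoin $(0,\ldots,0,\sigma)$. This gives a basis of a sublattice of $M_{J+1}$ that contains $\vv_{J+1}$ and has rank at most $2r+3$. Apply Lemma~\ref{lem1} with $B=H^{15}$. The new vectors have norm at most $H^{17}$, and their integer span contains $\vv_{J+1}$.

Suppose that there are $2r+3$ new vectors. They have $H^{18(2r+3)}$ distinct combinations with integer coefficients in $[0,H^{18})$. The entries of these combinations are bounded by $(2r+3)H^{35}$, so their polynomial parts take at most $H^{36(r+1)}$ values. Two combinations must have the same polynomial part. Their difference is a non-zero vector of $M_{J+1}$ with $Q=0$ and with norm at most $H^{36}$. But all entries of such a vector are multiples of $\sigma>H^{36}$. This contradiction completes the induction.

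At the last stage one of the vectors has $Q_r\ne0$, because $pP_r\ne0$. For this vector write $e=Q*y-\sigma c$. We have computed a polynomial $Q$ of degree exactly $r$ and integers $c_0,\ldots,c_{N-r}$ such that
\begin{equation}\label{Q}
|Q|\le H^{18},\qquad |(Q*y)_j-\sigma c_j|\le H^{17},\qquad |c_j|\le H^{21}.
\end{equation}
The last bound follows from the first two, since $y_i<\mu$ and $\sigma\ge\mu/H^2$.

\medskip
{\bf An exact relation.} Consider the sequence
$$
e':=q\,Q*z-p\mu c=q\,Q*(z-y)+qe+(q\sigma-p\mu)c.
$$
By~\eqref{scale} and~\eqref{Q} its terms are bounded by $H^{19}+H^{18}+H^{33}\le H^{34}$. Hence the terms of $P*e'$ are bounded by $H^{36}<\mu$. They are also integer multiples of $\mu$, because
$$
P*e'=\mu\,(q\,Q*\kappa-p\,P*c).
$$
Therefore $P$ kills $e'_0,\ldots,e'_{N-r}$. The sequence $2^{n-s}e'=q\,Q*x-pmc$ consists of integers bounded by $m$. Lemma~\ref{lem2} with $d=3r$ and $A=2^{r^2}$ now gives
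\begin{equation}\label{exact}
\Phi*(Q*qx-pmc)=0.
\end{equation}
Here and in the next step, an identity between finite sequences is asserted at all places where both sides are defined from the given block.

\medskip
{\bf Solving the relation.} Compute a basis of the lattice
$$
M:=\big\{(t,\xi_0,\ldots,\xi_N)\in\ZZ^{N+2}:\ \Phi*(Q*\xi-tc)=0\big\}.
$$
A vector of $M$ is determined by $t$ and the first $\deg(\Phi Q)$ terms of $\xi$, so the rank of $M$ is $O(r^5)$. By~\eqref{exact}, $M$ contains $(pm,qx_0,\ldots,qx_N)$, whose norm is at most $2^{2r^2}$. Apply Lemma~\ref{lem1} with $B=2^{2r^2}$. Since $pm\ne0$, we obtain a vector $(t,\xi)\in M$ with $t\ne0$ and with norm $2^{O(r^5)}$.

Put $\omega:=pm\xi-tqx$. Then $Q*(\Phi*\omega)=0$. The sequence $\Phi*\omega$ consists of $N+1-\deg\Phi\ge r^9/2$ integers of size $2^{O(r^5)}$. For $d=3r$ and $\log A\ll r^5$, Lemma~\ref{lem2} requires only $O(r^8)$ terms. Hence $\Psi*\omega=\Phi*(\Phi*\omega)=0$, that is,
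$$
\frac{(\Psi*x)_j}{m'}=\frac{(\Psi*\xi)_j}{t},\qquad 0\le j\le N-D.
$$
The right hand side is known. All the lattices used have polynomial dimension and entries of polynomial length, so Proposition~\ref{prop2} is proved.

\section{The predictor: the proof of steps 3.1 -- 3.3}

The predictor guesses $0$ in the rounds $i\le N$. After receiving $y_i$ with $i\ge N$, it looks at the block $y_{i-N},\ldots,y_i$. As long as it has no scale, it runs the algorithm of Proposition~\ref{prop1} on this block. It keeps the first scale found for ever, and it applies Proposition~\ref{prop2} to that block and to all later ones. This scale defines $m'$. If no scale is ever found, we put $m':=m$.

On the blocks where no scale is found, $\Psi*x$ vanishes. So in all cases, after round $i\ge N$ the predictor has computed the numbers
\begin{equation}\label{eta}
\eta_j:=\frac{(\Psi*x)_j}{m'},\qquad 0\le j\le i-D.
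\end{equation}
The integers $m'\eta_j$ are bounded by $V:=2^n|\Psi|=2^{O(r^3)}$.

\medskip
{\bf Linear forms.} Define linear forms in $\vw=(w_*,w_0,\ldots,w_{D-1})$ by
$$
F_i(\vw):=w_i\quad(i<D),\qquad F_{j+D}(\vw):=\eta_jw_*-\sum_{t<D}\Psi_tF_{j+t}(\vw)\quad(j\ge0).
$$
The form $F_i$ is known after round $\max\{i,N\}$. Since $\Psi$ is monic, induction gives
$$
F_i(\vu)=x_i,\qquad\text{where }\ \vu:=(m',x_0,\ldots,x_{D-1}).
$$
The coefficients of $F_i$ have the common denominator $pm$. All roots of $\Psi$ lie in the closed unit disc, so these coefficients are bounded by $2^{n^{O(1)}}(i+1)^{D+1}$. Their length is therefore polynomial in $n$ and $\log(i+2)$.

\medskip
{\bf Exceptional rounds.} Here we use the ascending chain argument of Boyar and Krawczyk~\cite{boyar1,krawczyk}. Let $\Gamma_j\subset\QQ^{k+1}$ be the group generated by the vectors
$$
(\eta_{t-k},\ldots,\eta_t),\qquad k\le t\le j.
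$$
The predictor maintains its Hermite normal form. Call a round $i=j+D>N$ \emph{exceptional} if $\Gamma_j\ne\Gamma_{j-1}$.

The lattice $m'\Gamma_j$ is generated by integer vectors of norm at most $(k+1)V$. If it is non-zero, its covolume in its real span lies between $1$ and $((k+1)V)^{k+1}$. In an exceptional round either the rank increases or the covolume is at least halved. So there are $O(k^2\log(kV))=n^{O(1)}$ exceptional rounds.

Define $\theta=\theta_j\ge0$ by
$$
\Gamma_{j-1}\cap\big(\{0\}^k\times\QQ\big)=\{0\}^k\times\theta\ZZ.
$$
The sequence $\Psi*x$ satisfies the congruence in~\eqref{mrg}. Hence every $(v_0,\ldots,v_k)\in m'\Gamma_{j-1}$ satisfies $v_k\equiv a_{k-1}v_{k-1}+\cdots+a_0v_0\pmod m$. In particular,
\begin{equation}\label{theta}
\theta m'\in m\ZZ.
\end{equation}

\medskip
{\bf The guess.} The predictor runs the algorithm of Lemma~\ref{lem3} for the point $\vu$, whose coordinates have length $O(r^2)$. Let $\vw$ be the point that is currently proposed. In round $i=j+D>N$ the predictor looks for $\zeta\in\QQ$ with
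$$
(\eta_{j-k},\ldots,\eta_{j-1},\zeta)\in\Gamma_{j-1}.
$$
If there is no such $\zeta$, or if $\theta>0$ and $w_*\le0$, it guesses $0$. Otherwise it computes
$$
G:=\zeta w_*-\sum_{t<D}\Psi_tF_{j+t}(\vw).
$$
If $\theta=0$ it sets $\hat x:=G$. If $\theta>0$ it takes for $\hat x$ the element of $G+\theta w_*\ZZ$ that lies in $[0,\theta w_*)$. The guess is $\lfloor\hat x/2^{n-s}\rfloor$.

After receiving $y_i$, the predictor computes $\eta_j$, $\Gamma_j$ and $F_i$. Suppose that the round is not exceptional. Then $\zeta$ exists and $\eta_j\in\zeta+\theta\ZZ$. Consider the linear inequalities
\begin{equation}\label{ineq}
2^{n-s}y_i\le F_i(\vw)\le2^{n-s}(y_i+1)-1,\qquad F_i(\vw)\le\theta w_*-1,
\end{equation}
where the last one is included only if $\theta>0$. The point $\vu$ satisfies them. Indeed, $F_i(\vu)=x_i$, and for $\theta>0$ we have $x_i\le m-1\le\theta m'-1$ by~\eqref{theta}.

Suppose that the proposed point $\vw$ satisfies~\eqref{ineq} as well. If $\theta=0$ then $\zeta=\eta_j$ and $\hat x=F_i(\vw)$. If $\theta>0$ then $w_*>0$, and $F_i(\vw)$ is an element of $G+\theta w_*\ZZ$ in $[0,\theta w_*)$, so again $\hat x=F_i(\vw)$. In both cases the guess was $y_i$.

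Consequently, after a mistake in a non-exceptional round, one of the inequalities~\eqref{ineq} holds at $\vu$ and fails at $\vw$. The predictor passes its normal vector to the algorithm of Lemma~\ref{lem3} and receives a new point $\vw$. In all other rounds it leaves $\vw$ unchanged. By Lemma~\ref{lem3} there are only $n^{O(1)}$ such updates.

Every mistake occurs in one of the first $N+1$ rounds, in an exceptional round, or in a round with an update. So the total number of mistakes is $n^{O(1)}$. A round uses only the last $N+1$ outputs, the scale, the last $D$ forms, the last $k$ numbers $\eta_t$, a basis of $\Gamma_{j-1}$ and the state of the algorithm of Lemma~\ref{lem3}. It therefore takes time polynomial in $n$ and $\log(i+2)$. This proves Theorem~\ref{th1}.

\section{The case of a prime modulus}

We now prove Theorem~\ref{th2}. Here $k=2$ and $r\ll\sqrt n$. Since $a\not\equiv1$ and $x_1\ne x_0$, we can write $x_i\equiv\beta a^i+\gamma\pmod m$ with $\beta\not\equiv0$. For every $R\in\ZZ[X]$ with $R(1)=0$ this gives
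\begin{equation}\label{eval}
(R*x)_j\equiv\beta a^jR(a)\pmod m.
\end{equation}
Put $v:=\Psi*x$. The order of $a$ exceeds $18r^2$, so $\Psi(a)\not\equiv0$. Hence $v_j\not\equiv0$ and $v_{j+1}\equiv av_j\pmod m$.

Let $d:=\lceil(D+1)\log_2(2V^2)\rceil\ll r^8$. The numbers $g_T:=\gcd(v_0,\ldots,v_T)$ form a chain of divisors of $v_0$. So there is a $T$ with $d^6\le T\le d^6+\log_2V+1$ and $g_{T-1}=g_T$. The numbers~\eqref{eta} are positive multiples of the $v_j$ by a common factor. From $n^{O(1)}$ outputs we can therefore compute such a $T$ and the integers $\bar v_j:=v_j/g_T$ for $j\le T$.

The first coordinates of the vectors $(\bar v_j,\bar v_{j+1})$, $0\le j<T$, have no common factor. Hence we can compute generators of the form $(1,a')$ and $(0,M)$ for the group that these vectors generate, with $0\le M\le2V^2$. As $m\nmid g_T$, we have
$$
a'\equiv a\pmod m,\qquad M\equiv0\pmod m.
$$

We claim that $0<M\le dm$. Suppose not. Put $M_1:=M$ if $M\neq0$ and $M_1:=2V^2$ otherwise. Then $(d+1)m\le M_1\le2V^2$. The monic polynomial $F:=(X-a')\Psi$ satisfies
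$$
(F*x)_j=v_{j+1}-a'v_j\equiv0\pmod{M_1},\qquad 0\le j<T.
$$
The ring $\ZZ[X]/(M_1,F)$ has $M_1^{D+1}<2^{d+1}$ elements. So the ideal $(M_1,F)$ contains a non-zero polynomial $R$ of degree at most $d$ with coefficients in $\{0,\pm1\}$. Division of $R$ by $F$ shows that $(R*x)_j\equiv0\pmod{M_1}$ for $0\le j\le T+D-\deg R$. These integers are smaller than $(d+1)m$ in absolute value, so $R$ kills $x_0,\ldots,x_{T+D}$.

By Lemma~\ref{lem2} with $A=2^n$, the polynomial $\Phi_d$ kills the same terms. Since $T\ge\deg\Phi_d$, the congruence~\eqref{eval} gives $\Phi_d(a)\equiv0\pmod m$. Thus the order of $a$ is at most $2d^2\ll n^8$, contrary to the hypothesis. This proves the claim.

Finally, $m$ is a prime greater than $d$, and $M/m\le d$. We obtain $m$ by removing from $M$ all its prime factors up to $d$, and then $a\equiv a'\pmod m$. This proves Theorem~\ref{th2}.

\end{document}
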